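# Endpoint derivative estimates for weak solutions of the Navier–Stokes equations, up to a no-slip boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite-energy weak solution of the three-dimensional Navier–Stokes equations in a smooth bounded domain with no-slip condition satisfies, for positive times and up to the boundary, $\nabla^2u\in L^{4/3}$, $\nabla^2p\in L^1$ and $\nabla u\in L^\infty_tL^1_x$. The wall shear stress lies in $L^{3/2}$, with a bound that does not degenerate as the viscosity vanishes. In the interior, and on $\mathbb R^3$, we prove $\nabla^3u\in L^1_{\rm loc}$. These results need no energy inequality. For suitable solutions on $\mathbb R^3$ we also obtain the strong endpoint $L^{4/(k+1)}$ for $\nabla^ku$, for every $k$.

## 1. Introduction

Let $\Omega$ be $\mathbb R^3$, or a bounded domain with smooth boundary $\Gamma$. We consider
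$$\partial_tu+u\cdot\nabla u+\nabla p=\Delta u,\qquad \operatorname{div}u=0,\qquad u|_\Gamma=0,\qquad u(0)=u_0. \tag{1.1}$$
A *weak solution* is a field $u\in C_w([0,T];L^2_\sigma)\cap L^2(0,T;H^1_0)$ that satisfies (1.1) against solenoidal test fields. All Leray–Hopf solutions are included. It is *suitable* if it satisfies the local energy inequality of [CKN]. Put
$$\mathcal D=\int_0^T\!\!\int_\Omega|\nabla u|^2 .$$
The integral $\iint|\nabla^ku|^{4/(k+1)}$ scales like $\mathcal D$. We ask whether the dissipation controls it, and whether this remains true at a wall.

### Previous results

**Away from walls.** Constantin [C] constructed periodic weak solutions with $\operatorname{curl}u\in L^\infty_tL^1_x$ and $\nabla^2u\in L^{4/3-\varepsilon}$. Lions [L] obtained $L^{4/3,\infty}$. For smooth solutions, Vasseur [V] and Choi–Vasseur [CV] reached $L^{4/(k+1),\infty}_{\rm loc}$ for $\nabla^ku$, and [CV] constructed weak solutions satisfying such bounds for orders below $3$.

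The best result is that of Vasseur and Yang [VY1]. Suitable solutions satisfy $\nabla^2u\in L^{4/3,q}_{\rm loc}$ for every $q>4/3$. Smooth solutions satisfy an a priori bound on $|\nabla^{k-1}\operatorname{curl}u|^{4/(k+1)}$ in $L^{1,q}_{\rm loc}$ for every $q>1$. The Lebesgue endpoints $q=4/3$ and $q=1$ were left open.

**At a no-slip wall.** Linear Stokes theory gives $\nabla^2u,\nabla p\in L^{5/4}$ up to the boundary [S, SW, GS]. I know of no better isotropic exponent. The $L^{4/3,\infty}$ bounds in domains [L, Y] degenerate at the wall, and the proof of the $L^1$ vorticity bound does not control the vorticity created there.

In [VY2], Vasseur and Yang formally derived the bound $\iint_\Gamma|\operatorname{curl}u|^{3/2}\lesssim\mathcal D$. They proved a weak-$L^{3/2}$ substitute for certain solution-dependent averages of the wall vorticity [VY2, VY3].

### New results

**Theorem 1.** *Let $\Omega\subset\mathbb R^3$ be a smooth bounded domain and $0<t_0<T\le1$. Every weak solution satisfies*
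$$\int_{t_0}^T\!\!\int_\Omega\big(|\nabla^2u|^{4/3}+|\nabla^2p|\big)+\int_{t_0}^T\!\!\int_\Gamma|\nabla u|^{3/2}+\operatorname*{ess\,sup}_{t_0<t<T}\int_\Omega|\nabla u|\le C_\Omega\,\mathcal E,$$
*where $\mathcal E=\mathcal D+t_0^{-1/2}\|u_0\|_2+t_0^{-1}$. Moreover, $\nabla^3u\in L^1_{\rm loc}((0,T]\times\Omega)$.*

Longer time intervals are handled by subdivision.

**Theorem 2.** *Let $u$ be a weak solution on $(0,T)\times\mathbb R^3$.*

*(a) For $k=2,3$ the distribution $\nabla^ku$ is a locally integrable function, and*
$$\int_0^T\!\!\int_{\mathbb R^3}\Big(|\nabla^ku|^{\frac4{k+1}}-C_kt^{-2}\Big)_+\le C_k\,\mathcal D. \tag{1.2}$$

*(b) If $u$ is suitable, then (1.2) holds for every $k\ge2$. Here the derivatives are taken on the regular set, which has full measure.*

*The constants depend only on $k$.*

Since $f\mathbf 1_{f>2c}\le2(f-c)_+$, Theorem 2 contains the endpoint $q=1$ of the main theorem of [VY1].

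If $u^\nu$ is a weak solution with viscosity $\nu$, then $\nu^{-1}u^\nu(t/\nu,x)$ solves (1.1). Theorem 1 therefore gives the following.

**Corollary 3.** *If $\nu T\le 1$, then*
$$\int_{t_0}^T\!\!\int_\Gamma|\nu\nabla u^\nu|^{3/2}\le C_\Omega\Big(\nu\int_0^T\!\!\int_\Omega|\nabla u^\nu|^2+\sqrt{\nu/t_0}\,\|u_0^\nu\|_2+\nu/t_0\Big).$$

For positive times this is the estimate predicted in [VY2], up to terms that vanish with $\nu$. For Leray–Hopf solutions with bounded initial energy, the wall stress is thus bounded in $L^{3/2}((t_0,T)\times\Gamma)$ uniformly in $\nu$. It tends to zero strongly whenever the dissipation does. Unlike the averaged estimate of [VY3], this bound uses the dissipation in all of $\Omega$.

All these estimates are at the scaling of the energy, so they do not imply regularity. We do not claim that $\nabla^3u$ is integrable up to the wall.

### Method

As in [V, CV, VY1], we remove the transport term by moving with the fluid. We follow exact particle paths and replace $\varepsilon$-regularity by a representation formula in the moving frame. Each estimate then reduces to an inequality for functions of time alone. In one dimension the relevant stopping scale satisfies a *strong* bound (Lemma 4), which removes the logarithmic loss. A similar mechanism underlies the interpolation inequalities for $BV$ in [CDDD].

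At the wall, the main new ingredient is an $L^1$ estimate for the Hessian of the Stokes pressure (Proposition 8). It allows the same one-dimensional argument to be run at each boundary point.

## 2. Preliminaries

Implicit constants depend only on fixed cutoffs and orders of differentiation, and on $\Omega$ when it is bounded. In that case $d(x)=\operatorname{dist}(x,\Gamma)$, and $u$ is extended by zero. The extension is solenoidal and lies in $L^2_tH^1(\mathbb R^3)$.

On $\mathbb R^3$ the pressure is $p=\mathcal R_i\mathcal R_j(u_iu_j)$, where $\mathcal R_i$ are the Riesz transforms. In both settings $\nabla p\in L^{5/4}((\varepsilon,T)\times\Omega)$ for all $\varepsilon>0$.

We write $M$ for the centered maximal operator and $\operatorname{avg}$ for an average. Fix a radial mollifier $0\le\eta\in C_c^\infty(B_1)$. Fix also $\chi\in C_c^\infty([0,1)\times B_1)$ with $\chi=1$ on $[0,\frac14]\times B_{1/2}$, and put $\chi_r(\tau,y)=\chi(\tau/r^2,y/r)$.

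Let $G_\tau$ be the heat kernel and $E_\tau=(-\Delta)^{-1}G_\tau$, so that
$$|\nabla^jE_\tau(y)|\lesssim(\sqrt\tau+|y|)^{-1-j}.$$
For a kernel $K(\tau,y)$ write $K'=(\partial_\tau-\Delta)K$. A *bump at scale $\ell$* is a function $\phi\in C_c^\infty(B_\ell)$ with $|\nabla^j\phi|\le\ell^{-3-j}$ for $j\le6$.

### 2.1. Oscillation of the velocity

At each time, and for $\lambda\in2^{\mathbb Z}$, define
$$a(x)=\sup_{r>0}\frac1r\Big(\operatorname*{avg}_{B_r(x)}|u-u(x)|^4\Big)^{1/4},\qquad \beta_\lambda(x)=\frac1\lambda\inf_{P\text{ affine}}\Big(\operatorname*{avg}_{B_\lambda(x)}|u-P|^2\Big)^{1/2}.$$
Then
$$\|a\|_2^2+\sum_\lambda\|\beta_\lambda\|_2^2\lesssim\|\nabla u\|_2^2. \tag{2.1}$$
Indeed, the Sobolev–Poincaré inequality and $|u(x)-\operatorname{avg}_{B_r(x)}u|\lesssim rM(\nabla u)(x)$ give $a\lesssim(M|\nabla u|^{12/7})^{7/12}$ a.e. The bound on $\beta_\lambda$ is the $L^2$ case of Dorronsoro's theorem [D]. To check it, take for $P$ the first-order Taylor polynomial of $u*\eta_\lambda$ at $x$ and use Plancherel's theorem. The multiplier is $O(\min(\lambda^2|\xi|^2,1))$.

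Let $\phi$ be a bump at scale $\ell$, and let $1\le j\le6$, $\sigma>0$ and $N>5$. The definition of $a$ gives
$$|\nabla^ju*\phi|\lesssim\ell^{1-j}a,\qquad \int\frac{|u(x-y)-u(x)|^2}{(\sigma+|y|)^{N}}\,dy\lesssim\sigma^{5-N}a(x)^2. \tag{2.2}$$
We also use Young's inequality in the form
$$(r^{1-k}a+r^{-1-k})^{\frac4{k+1}}\lesssim a^2+r^{-4}. \tag{2.3}$$

### 2.2. A stopping scale in one dimension

**Lemma 4.** *Let $\theta\in\{\frac12,1\}$ and $0\le m\in L^1(0,T)$. There is a continuous function $r(t)>0$, with $r(t)^2\le t/10$, such that:*

*(i) $\displaystyle r(t)^{2\theta}\int_{t-2r(t)^2}^tm\le1$, and $r(t)^{-2\theta}\le(10/t)^\theta+\|m\|_1$.*

*(ii) $\displaystyle\int_0^T\big(r^{-2-2\theta}-(10/t)^{1+\theta}\big)_+dt\lesssim\|m\|_1$.*

*(iii) For $0<\delta\le1$, the function*
$$I_\delta m(t)=r(t)^{-2\delta}\int_{t-2r(t)^2}^t(t-s)^{\delta-1}m(s)\,ds$$
*satisfies $\|I_\delta m\|_1\le C_\delta\|m\|_1$.*

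*Proof.* We may assume $m\neq0$, and we extend it by zero. For $t\in\mathbb R$ let $h(t)>0$ be the unique number such that
$$h(t)^\theta\int_{J_t}m=1,\qquad J_t=(t-10h(t),\,t+10h(t)).$$
If $h(s)<h(t)-|t-s|/10$, then $J_s\subset J_t$, which contradicts the definition. So $h$ is $\frac1{10}$-Lipschitz. Put $r^2=\min(h,t/10)$. Then (i) is immediate. If $|t-s|\le2r(t)^2$, then $r(s)^2/r(t)^2\in[\frac45,\frac65]$, so (iii) follows from Fubini's theorem.

For (ii) we select disjoint intervals, taking the *shortest* first. Given $t_1,\dots,t_{j-1}$, consider the times $t$ for which $J_t$ misses $J_{t_1},\dots,J_{t_{j-1}}$. Choose $t_j$ among them with $h(t_j)$ at most twice the infimum. By disjointness,
$$\sum_jh(t_j)^{-\theta}\le\|m\|_1 .$$
So either the selection stops or $h(t_j)\to\infty$. In both cases each $J_t$ meets some $J_{t_j}$. For the first such $j$ we have $h(t_j)\le2h(t)$, and hence $|t-t_j|\le30h(t)$. Therefore
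$$\int_{\mathbb R}h^{-1-\theta}\lesssim\sum_j\int_{\mathbb R}\frac{dt}{(h(t_j)+|t-t_j|)^{1+\theta}}\lesssim\sum_jh(t_j)^{-\theta}\le\|m\|_1.\qquad\square$$

### 2.3. Trajectories

By DiPerna–Lions [DL], $u$ has a flow $X(t,x_0)$ on $\mathbb R^3$. Each map $X(t,\cdot)$ preserves Lebesgue measure. For a.e. $x_0$ the path $X(t)=X(t,x_0)$ is absolutely continuous and solves $\dot X=u(t,X)$.

Along a trajectory we write $a(s)=a(s,X(s))$, and similarly for $\beta_\lambda$. **Convolutions at time $s$ are then evaluated at $X(s)$.** We put $\tilde u(s,y)=u(s,y)-u(s,X(s))$. By (2.1),
$$\int\!\!\int_0^T\Big(a(s)^2+\sum_\lambda\beta_\lambda(s)^2\Big)ds\,dx_0\lesssim\mathcal D. \tag{2.4}$$
We only consider trajectories for which the inner integral is finite.

Suppose that $\Omega$ is bounded. For $x\in\Omega$, the field $u$ vanishes on a fixed fraction of $B_{2d(x)}(x)$. Hence $|\dot X|\lesssim a\,d(X)$ while $X\in\Omega$. By Grönwall's inequality, trajectories neither enter nor leave $\Omega$.

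Now let $r$ come from Lemma 4 with $\theta=1$ and $m\ge\Lambda a^2$. Then $\int_{t-2r^2}^ta\le(2/\Lambda)^{1/2}$. So, for a large constant $\Lambda=\Lambda(\Omega)\geq 1$,
$$|X(s)-X(t)|\le d(X(t))/8\qquad\text{for } t-2r(t)^2\le s\le t. \tag{2.5}$$

**Lemma 5.** *Suppose that $r^2<t$ and $\overline{B_r(X(s))}\subset\Omega$ for $s\in[t-r^2,t]$. For a matrix-valued $K\in C_c^\infty([0,r^2)\times B_r)$,*
$$K(0)*u(t)=-\int_{t-r^2}^t\Big[K'*u+K*\operatorname{div}(\tilde u\otimes\tilde u)+K*\nabla p\Big]ds, \tag{2.6}$$
*where the kernels are taken at $\tau=t-s$. For a scalar $\Phi$ in the same class and any multi-index $\alpha$,*
$$|\Delta\Phi(0)*\partial^\alpha u(t)|\lesssim\int_{t-r^2}^t\Big[|\Phi'*\Delta\partial^\alpha u|+|\nabla^{3+|\alpha|}\Phi*(\tilde u\otimes\tilde u)|\Big]ds. \tag{2.7}$$

*Proof.* By (1.1), the function $K(t-s)*u(s)$ is absolutely continuous in $s$ with values in $C^2$, locally near the trajectory. So the chain rule applies along $X$. Since $(u-\dot X)\cdot\nabla u=\operatorname{div}(\tilde u\otimes\tilde u)$, the derivative along $X$ is minus the bracket in (2.6).

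For (2.7), take $K=\partial^\alpha(\nabla^2\Phi-\Delta\Phi\,\mathrm{Id})$. Then $K*\nabla p=0$ and $K*u=-\Delta\Phi*\partial^\alpha u$. $\square$

## 3. Second and third derivatives in the interior

**Lemma 6.** *Under the assumptions of Lemma 5, let $\phi$ be a bump at any scale $\ell$, and let $k\in\{2,3\}$. Then*
$$|\nabla^ku(t)*\phi|\lesssim r^{1-k}\Big(a(t)+\operatorname*{avg}_{(t-r^2,t)}a\Big)+\int_{t-r^2}^t\frac{a(s)^2\,ds}{(\ell^2+t-s)^{(k-1)/2}}. \tag{3.1}$$

*Proof.* If $\ell>r/4$, this follows from (2.2). Otherwise take $\Phi=\chi_r\cdot(E_\tau*\phi)$. Then
$$|\nabla^j\Phi(\tau,y)|\lesssim(\ell+\sqrt\tau+|y|)^{-1-j},\qquad j\le 6. \tag{3.2}$$
The derivatives of $\chi_r$ vanish unless $|y|\ge r/2$ or $\tau\ge r^2/4$. Hence $\Delta\Phi(0)+\phi$ and $\Phi'(\tau)$ are bounded multiples of bumps at scale $r$. By (2.7) and (2.2),
$$|\nabla^ku(t)*\phi|\lesssim r^{1-k}\Big(a(t)+\operatorname*{avg}_{(t-r^2,t)}a\Big)+\int_{t-r^2}^t|\nabla^{k+3}\Phi*(\tilde u\otimes\tilde u)|\,ds. \tag{3.3}$$
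Now use (3.2) and the second part of (2.2) with $N=k+4$. $\square$

For $k=3$ the kernel in (3.1) just fails to be integrable as $\ell\to0$. We recover the endpoint from the cancellation in (3.3). Put
$$f_k=\sup_{\varepsilon>0}|\nabla^ku*\eta_\varepsilon|.$$

**Proposition 7.** *Along a trajectory, let $m\ge a^2$ be integrable, and let $r=r(t)$ come from Lemma 4 with $\theta=1$. For a.e. $t$ such that $\overline{B_r(X(s))}\subset\Omega$ for all $s\in[t-2r^2,t]$, we have at $(t,X(t))$*
$$f_2^{4/3}+f_3\lesssim r^{-4}+a^2+I_{1/3}m+I_{1/2}m+\sum_{\lambda}\lambda^{-2}\int_{(t-\lambda^2)_+}^t\beta_\lambda^2\,ds .$$

*Proof.* Let $\bar m=a^2\mathbf 1_{(t-2r^2,t)}$. Then $\int\bar m\le r^{-2}$, so $\operatorname{avg}_{(t-r^2,t)}a\le r^{-2}$. Thus (2.3) handles the first terms of (3.1) and (3.3). It also handles the scales $\varepsilon>r/4$. By Hölder's inequality,
$$\Big(\int_{t-r^2}^t\frac{a^2\,ds}{(t-s)^{1/2}}\Big)^{4/3}\le r^{-2/3}\int_{t-r^2}^t\frac{a^2\,ds}{(t-s)^{2/3}}\le I_{1/3}m(t). \tag{3.4}$$
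This proves the bound on $f_2$. It remains to estimate the last integral of (3.3) for $k=3$ and $\phi=\eta_\varepsilon$, with $\varepsilon\le r/4$.

*Step 1: cancellation.* For this $\phi$, the bound (3.2) holds for every $j$. A dyadic partition of unity in $y$, starting at the scale $\max(\varepsilon,\sqrt\tau)$, gives
$$\Phi(\tau)=\sum_{\sqrt\tau\le\lambda\le4r}\lambda^2\phi_{\lambda},\qquad \phi_\lambda=\phi_{\lambda,\tau}\in C_c^\infty(B_\lambda),\qquad|\nabla^j\phi_\lambda|\le C_j\lambda^{-3-j}.$$
Let $\gamma_\lambda(s)=\lambda^2\sup|\nabla^3u(s)*\psi|$, the supremum being over bumps $\psi$ at scale $\lambda$. We claim that
$$|\nabla^6\phi_\lambda*(\tilde u\otimes\tilde u)|\lesssim\lambda^{-4}\big(\beta_\lambda^2+a\gamma_\lambda\big). \tag{3.5}$$

Write $\tilde u(s,X(s)-y)=P(y)+w(y)$, where $P$ is the $L^2(B_\lambda)$ projection onto affine maps. Then $|P|+\lambda|\nabla P|\lesssim\lambda a$ on $B_\lambda$, and $\operatorname{avg}_{B_\lambda}|w|^2=\lambda^2\beta_\lambda^2$. The term $P\otimes P$ contributes zero. The term $w\otimes w$ contributes $O(\lambda^{-4}\beta_\lambda^2)$.

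For the cross terms, let $|\alpha|=6$ and write
$$P\,\partial^\alpha\phi_\lambda=\partial^\alpha(P\phi_\lambda)-\sum_i\alpha_i\,\partial_iP\;\partial^{\alpha-e_i}\phi_\lambda .$$
This is a sum of third derivatives of bumps at scale $\lambda$, with coefficients $O(a\lambda^{-2})$. Third derivatives annihilate affine maps, so we may pair it with $u(s,X(s)-y)$ in place of $w$. The result is $O(a\lambda^{-4}\gamma_\lambda)$, which proves (3.5).

The integral in (3.3) is therefore at most
$$C\sum_{\lambda\le4r}\lambda^{-2}\int_{t-\min(\lambda,r)^2}^t\big(\beta_\lambda^2+a\gamma_\lambda\big)\,ds. \tag{3.6}$$

*Step 2: summation.* Let $\kappa_\lambda(\tau)=\lambda^2(\lambda^2+|\tau|)^{-2}$, and let $\star$ denote convolution in time. Apply (3.1) at a time $s\in(t-r^2,t)$, with the same $r$. By Cauchy–Schwarz and $\int\bar m\le r^{-2}$,
$$\gamma_\lambda(s)^2\lesssim\frac{\lambda^4}{r^4}\Big(a(s)^2+\operatorname*{avg}_{(s-r^2,s)}a^2\Big)+\frac{\lambda^2}{r^2}\,\kappa_\lambda\star\bar m(s)\lesssim\frac{\lambda^2}{r^2}\big(\bar m+\kappa_\lambda\star\bar m\big)(s).$$
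The last step uses $\kappa_\lambda\gtrsim\lambda^2r^{-4}$ on $[0,r^2]$. It follows that
$$a\gamma_\lambda\lesssim\frac\lambda r\,(\bar m+\kappa_\lambda\star\bar m).$$
Shifts of size at most $\lambda^2$ change $\kappa_\lambda$ by a bounded factor. Also $\sum_\lambda\lambda\kappa_\lambda(\tau)\lesssim|\tau|^{-1/2}$. So the terms $a\gamma_\lambda$ contribute to (3.6) at most
$$\frac Cr\sum_\lambda\lambda\,\kappa_\lambda\star\bar m(t)\lesssim I_{1/2}m(t).\qquad\square$$

**Proof of Theorem 2(a).** Take $m=a^2$. By Proposition 7 and Lemma 4(ii), (iii), almost every trajectory satisfies
$$\int_0^T\big(f_2^{4/3}+f_3-Ct^{-2}\big)_+(t,X(t))\,dt\lesssim\int_0^T\Big(a^2+\sum_\lambda\beta_\lambda^2\Big)dt .$$
Integrate in $x_0$, and use (2.4) and the preservation of measure. This gives (1.2) with $f_k$ in place of $|\nabla^ku|$.

The functions $\nabla^ku*\eta_\varepsilon$ are dominated by $f_k\in L^1_{\rm loc}$. Their distributional limit $\nabla^ku$ is therefore a function bounded by $f_k$. $\square$

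**Proof of the last assertion of Theorem 1.** Fix $\rho>0$. On trajectories in $\Omega$ take $m=\Lambda a^2+\rho^{-4}$. Lemma 4(i) gives $r\le\rho$. By (2.5), Proposition 7 applies whenever $d(X(t))\ge8\rho$. Since $|\Omega|<\infty$, the same integration gives $f_3\in L^1((t_0,T)\times\{d\ge8\rho\})$ for every $t_0>0$. $\square$

## 4. Derivatives of all orders

We use two known facts.

The first is that for solenoidal $u\in H^1(\mathbb R^3)$, the div–curl lemma of [CLMS] gives the Hardy space bound
$$\|\nabla^2\mathcal R_i\mathcal R_j(u_iu_j)\|_{\mathcal H^1}\lesssim\|\nabla u\|_2^2. \tag{4.1}$$

The second is [VY1, Lemma 3.1], with its parameter $\delta$ fixed. Write $Q_r=(-r^2,0)\times B_r$. There are $\varepsilon_*,c_j,C_j>0$ with the following property. If a suitable solution $v$ on $(-9,0)\times\mathbb R^3$, possibly written in a moving frame, satisfies
$$\int v(s,y)\eta(y)\,dy=0\ \text{ for a.e. }s,\qquad\int_{Q_3}|\nabla v|^2\le\varepsilon_*, \tag{4.2}$$
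then $|\nabla^j\operatorname{curl}v|\le C_j$ on $Q_{c_j}$ for every $j\ge0$.

**Proof of Theorem 2(b).** Let
$$b(t,x)=\sup\{|\nabla^2p(t)*\eta_\ell(y)|:\ \ell>0,\ |y-x|\le10\ell\}.$$
By (4.1) and the maximal characterization of $\mathcal H^1$ [FS], we have $\iint b\lesssim\mathcal D$. Along a trajectory, apply Lemma 4 with $\theta=1$ and $m=L(a^2+b)$, where $L$ is a large absolute constant. It suffices to prove that for a.e. $t$
$$|\nabla^ku(t,X(t))|\lesssim r(t)^{-1-k}+r(t)^{1-k}a(t). \tag{4.3}$$
Indeed, (2.3), Lemma 4(ii) and integration over trajectories then give (1.2).

Translate and rescale so that $t=0$ and $r(t)=4$. Then $\int_{-16}^0(a^2+b)\le1/L$. Let $Y$ solve $\dot Y=(u*\eta)(s,Y)$ with $Y(0)=X(0)$. By the equation, $Y\in W^{2,\infty}$. As long as $|Y-X|\le1$ we have $|\dot Y-\dot X|\lesssim a$. For large $L$ it follows that $|Y-X|\le1$ on $[-16,0]$. Set
$$v(s,y)=u(s,Y+y)-\dot Y,\qquad\pi(s,y)=p(s,Y+y)+\ddot Y\cdot y .$$
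This is a suitable solution with $\int v\eta=0$ and $\|v(s)\|_{L^4(B_8)}\lesssim a(s)$.

Let $\pi_1=\mathcal R_i\mathcal R_j(\mathbf 1_{B_8}v_iv_j)$. Then $\|\pi_1\|_2\lesssim a^2$, and $\pi_2=\pi-\pi_1$ is harmonic in $B_8$. By the mean value property, $\pi_2=\pi*\eta-\pi_1*\eta$ on $B_4$. Hence $|\nabla^2\pi_2|\lesssim b+a^2$ there.

Testing the equation for $v$ with $\eta$ gives $|\nabla\pi*\eta(0)|\lesssim a+a^2$, and so $|\nabla\pi_2(0)|\lesssim a+a^2$. After subtracting a function of time from $\pi$, we get
$$\|\pi(s)\|_{L^2(B_4)}\lesssim a+a^2+b .$$

These norms of $v$ and $\pi$ suffice to close the local energy inequality, as in [GP]. Let $\varphi$ be a cutoff supported in $(-16,0]\times B_4$ and equal to $1$ on $Q_3$. Put $\mathcal Y=\operatorname{ess\,sup}_s\|\varphi v\|_2^2+\iint\varphi^2|\nabla v|^2$. Testing with $\varphi^2$ gives
$$\mathcal Y\lesssim\int_{-16}^0\|v\|_{L^2(B_4)}^2+\mathcal Y^{1/2}\int_{-16}^0\big(\|v\|^2_{L^4(B_4)}+\|\pi\|_{L^2(B_4)}\big)\lesssim L^{-1}+L^{-1/2}\mathcal Y^{1/2}.$$
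So (4.2) holds if $L$ is large.

By weak continuity, the resulting vorticity bounds also hold at $s=0$. Interior estimates for $\Delta\tilde u=-\operatorname{curl}\operatorname{curl}u$ then give $|\nabla^ku(0,X(0))|\lesssim1+a(0)$. This is (4.3). $\square$

## 5. The pressure up to the boundary

From now on $\Omega$ is bounded and $q=5/4$. Let $\mathbb P$ be the Leray projection, $\mathbb Q=I-\mathbb P$, and $A$ the Stokes operator. We use three classical facts.

**(S1)** The projections $\mathbb P$ and $\mathbb Q$ are bounded on $L^q$ and on $W^{1,q}$. For $g\in L^q_\sigma$, the field $e^{-tA}g$ is smooth on $(0,\infty)\times\overline\Omega$, and
$$\|e^{-tA}g\|_{W^{j,q}}\lesssim t^{-j/2}\|g\|_q\qquad(0<t\le2).$$
This follows from analyticity of the semigroup [G] and stationary Stokes regularity.

**(S2)** Let $w_0\in L^q_\sigma\cap W^{2/5,q}$ and $f\in L^q((0,2)\times\Omega)$. The Stokes solution with these data satisfies, on $(0,2)\times\Omega$,
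$$\|w\|_{L^q_tW^{2,q}_x}+\|\nabla\pi\|_{L^q}\lesssim\|w_0\|_{W^{2/5,q}}+\|f\|_{L^q}.$$
No tangential boundary condition on $w_0$ is needed, because $2-2/q=2/5<1/q$. See [S, GS], and [Am] for the space of initial data.

**(S3)** Write the Neumann function as $N(x,y)=E_0(x-y)+N_1(x,y)$. Then $\mathbb Qg=\nabla_x\int\nabla_yN\cdot g(y)\,dy$, and
$$|\nabla_x^j\nabla_yN_1(x,y)|\lesssim(d(y)+|x-y|)^{-2-j}.$$
For $|x-y|\ge d(y)/2$ this follows from $|N|\lesssim|x-y|^{-1}$ and rescaled Schauder estimates. For $|x-y|<d(y)/2$ it follows from the maximum principle, since $\nabla_yN_1$ is harmonic in $x$.

Define $\Pi(t)=\mathbb Q\Delta e^{-tA}\mathbb P$. Thus $\Pi(t)g$ is the pressure gradient of the Stokes flow with initial value $\mathbb Pg$. By (S1),
$$\|\Pi(t)g\|_{W^{1,q}}\lesssim t^{-3/2}\|g\|_q. \tag{5.1}$$

**Proposition 8.** *For $g\in L^q(\Omega)$,*
$$\int_0^2\|\Pi(t)g\|_{W^{1,1}(\Omega)}\,dt\lesssim\|g/d\|_{L^1(\Omega)}.$$

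*Proof.* Call $g$ an *atom* if, for some $y\in\Omega$ and $\rho=d(y)/4$, we have $g\in C_c^\infty(B_\rho(y))$ and $|\nabla^jg|\le\rho^{-2-j}$ for $j\le4$. We first show that the left side is bounded uniformly over atoms.

*Step 1: a weighted estimate.* Put $W(x)=\rho+|x-y|$ and $w_0=\mathbb Pg$. By (S3),
$$|\nabla^jw_0|\lesssim\rho W^{-3-j},\qquad j\le2. \tag{5.2}$$
A field satisfying (5.2) for $j\le1$ has $L^q$ norm $O(\rho^{2/5})$ and $W^{1,q}$ norm $O(\rho^{-3/5})$. By interpolation, its $W^{2/5,q}$ norm is $O(1)$. So by (S2), $w=e^{-tA}w_0$ and $\nabla\pi=\Pi(t)g$ satisfy
$$\|w\|_{L^q_tW^{2,q}_x}+\|\nabla\pi\|_{L^q}\lesssim1. \tag{5.3}$$

Fix finitely many smooth vector fields $Y_i$ on $\overline\Omega$, tangent to $\Gamma$, whose span has dimension at least two at every point. Let $Z$ be one of the fields $\rho Y_i$ or $(x_l-y_l)Y_i$. Then $|Z|\lesssim W$ and $\|Z\|_{C^3}\lesssim1$. Set
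$$v=\operatorname{curl}(w\times Z)=Z\cdot\nabla w-w\cdot\nabla Z+(\operatorname{div}Z)w .$$
For $t>0$ this field is smooth, solenoidal and zero on $\Gamma$. It solves
$$\partial_tv-\Delta v+\nabla(Z\cdot\nabla\pi)=f,\qquad|f|\lesssim|\nabla^2w|+|\nabla w|+|w|+|\nabla\pi| .$$

Let $v_0=\operatorname{curl}(w_0\times Z)$. On $\Gamma$ the field $w_0\times Z$ is normal, so $v_0$ is tangential. Thus $v_0\in L^q_\sigma$, and it satisfies (5.2) for $j\le1$. Also $v(\varepsilon)\to v_0$ in $W^{-1,q}$ as $\varepsilon\to0$. Since the adjoint semigroup maps into $W_0^{1,q'}$, we may let $\varepsilon\to0$ in Duhamel's formula started at time $\varepsilon$. So $v$ is the Stokes solution with data $(v_0,f)$.

Now (S2) and (5.3) give $\|\nabla(Z\cdot\nabla\pi)\|_{L^q}\lesssim1$, and hence $\|(\nabla^2\pi)Z\|_{L^q}\lesssim1$.

The pressure $\pi$ is harmonic, and a symmetric trace-free $3\times3$ matrix that annihilates a plane is zero. By compactness, $|\nabla^2\pi|\lesssim\sum_i|(\nabla^2\pi)Y_i|$. Summing over all the fields $Z$, we obtain
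$$\|W\nabla^2\pi\|_{L^q((0,2)\times\Omega)}\lesssim1. \tag{5.4}$$

*Step 2: from $L^q$ to $L^1$.* By (5.3), $\nabla\pi$ is bounded in $L^1$. Since $q'=5$ and $\|W^{-1}\|_5\lesssim\rho^{-2/5}$, Hölder's inequality and (5.4) give $\int_0^{\min(\rho^2,2)}\|\nabla^2\pi\|_1\,dt\lesssim1$.

For $t>\rho^2$, split $\Omega$ at $|x-y|=L(t):=\rho(t/\rho^2)^{2/3}$. By (5.1) and $\|g\|_q\lesssim\rho^{2/5}$,
$$\begin{aligned}\|\nabla^2\pi(t)\|_1&\lesssim L^{3/5}\|\nabla^2\pi(t)\|_q+L^{-2/5}\|W\nabla^2\pi(t)\|_q\\&\lesssim\rho^{-2}(t/\rho^2)^{-11/10}+L^{-2/5}\|W\nabla^2\pi(t)\|_q .\end{aligned}$$
The time integral of the first term is bounded. So is that of the second, by Hölder's inequality, (5.4) and $\int_{\rho^2}^\infty L^{-2}dt=3$. This proves the bound for atoms.

*Step 3: general $g$.* By a Whitney partition of unity, mollification, (5.1) and Fatou's lemma, it suffices to treat $g\in C_c^\infty(B_{\rho/4}(y))$ with $\rho=d(y)/4$ and $\|g\|_1=\rho$. Put
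$$V(t,x)=\chi_\rho(t,x-y)\,(E_t*g)(x),\qquad v=\operatorname{curl}\operatorname{curl}V .$$
The derivatives of the cutoff are supported at parabolic distance $\gtrsim\rho$ from $\{0\}\times\operatorname{supp}g$. Therefore
$$v(0)=g+g_*+\nabla\operatorname{div}V(0),\qquad(\partial_t-\Delta)v=\rho^{-2}g_t,$$
where $g_*$ and $g_t$ are bounded multiples of atoms, and $g_t=0$ for $t\ge\rho^2$.

The field $v$ is solenoidal and compactly supported in $\Omega$, so $\mathbb Q\Delta v=0$. Apply $\mathbb Q\Delta$ to the Stokes Duhamel formula for $v$. This gives
$$\Pi(t)g=-\Pi(t)g_*-\rho^{-2}\int_0^{\min(t,\rho^2)}\Pi(t-s)g_s\,ds ,$$
and the bound for atoms finishes the proof. $\square$

**Proposition 9.** *For every weak solution and $0<t_1<T\le1$,*
$$\int_{t_1}^T\|\nabla p\|_{W^{1,1}(\Omega)}\,dt\lesssim\mathcal D+t_1^{-1/2}\|u_0\|_2 .$$

*Proof.* Let $F=-u\cdot\nabla u\in L^q((0,T)\times\Omega)$. By the Hardy and Sobolev inequalities,
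$$\|F/d\|_1+\|F\|_q\lesssim\|\nabla u\|_2^2 .$$
By the linear theory [SW, GS], $u(t)\in D(A)$ for a.e. $t$, and
$$u(t)=e^{-tA}u_0+\int_0^te^{-(t-s)A}\mathbb PF(s)\,ds,\qquad\nabla p=\mathbb QF+\mathbb Q\Delta u .$$
This is the usual splitting into Euler and Stokes pressures.

For the first part, $\|\mathbb QF\|_1\lesssim\|F\|_q$. In the formula (S3) for $\mathbb QF$, the Newtonian term is $\nabla\mathcal R_i\mathcal R_j(u_iu_j)$, whose gradient is controlled by (4.1). The gradient of the other term has $L^1$ norm at most
$$C\iint\frac{|F(y)|}{(d(y)+|x-y|)^4}\,dx\,dy\lesssim\|F/d\|_1 .$$
So $\|\mathbb QF\|_{W^{1,1}}\lesssim\|\nabla u\|_2^2$.

For the second part, let $0<\varepsilon<1$. Then
$$\mathbb Q\Delta e^{-\varepsilon A}u(t)=\Pi(t+\varepsilon)u_0+\int_0^t\Pi(t+\varepsilon-s)F(s)\,ds .$$
By (5.1) and Proposition 8, the right side obeys the required bound in $L^1(t_1,T;W^{1,1})$. It converges in that space as $\varepsilon\to0$, by continuity of translations and dominated convergence in $s$. The left side converges to $\mathbb Q\Delta u(t)$ in $L^q$ for a.e. $t$. $\square$

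## 6. Averages near the wall

With the pressure under control, we can treat (1.1) as a heat equation with Dirichlet condition. We need a trace bound for maximal functions. Its second part is due to Adams [Ad].

**Lemma 10.** *Let $g$ be defined on $\Omega$ and extended by zero. Then*
$$\int_\Gamma Mg\lesssim\|g/d\|_{L^1(\Omega)}\qquad\text{and}\qquad\int_\Gamma Mg\lesssim\|g\|_{W^{1,1}(\Omega)}.$$

*Proof.* The first bound follows from $Mg(\xi)\lesssim\int|g(y)||y-\xi|^{-3}dy$ and $\int_\Gamma|y-\xi|^{-3}dS(\xi)\lesssim1/d(y)$.

For the second, by extension and Fatou's lemma we may replace $g$ by a function in $C_c^\infty(\mathbb R^3)$. By the boxing inequality [Gu], for a.e. $\lambda$ the set $\{|g|>\lambda\}$ is covered by balls $B_{r_i}(x_i)$ with $\sum r_i^2\lesssim\operatorname{Per}\{|g|>\lambda\}$. For each ball,
$$\int_\Gamma M\mathbf 1_{B_{r_i}(x_i)}\lesssim\int_\Gamma\big(1+|\xi-x_i|/r_i\big)^{-3}dS\lesssim r_i^2 .$$
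Sum in $i$, integrate in $\lambda$, and use the coarea formula. $\square$

Let $\vartheta(t)\in[0,1]$ vanish for $t\le t_0/8$ and equal $1$ for $t\ge t_0/4$, with $|\dot\vartheta|\lesssim1/t_0$. Then
$$(\partial_t-\Delta)(\vartheta u)=f:=-\vartheta\nabla p+F_1,\qquad F_1=\vartheta F+\dot\vartheta u .$$
Define
$$e=\vartheta|\nabla^2p|+|F_1|/d,\qquad\mu(t,\xi)=M\big(|f(t)|+|u(t)|^2/d\big)(\xi)\quad(\xi\in\Gamma).$$
By Hardy's inequality, $\iint|u|^2/d^2\lesssim\mathcal D$ and $\iint|\dot\vartheta u|/d\lesssim(\mathcal D/t_0)^{1/2}\le\mathcal E$. So Proposition 9 and Lemma 10 give
$$\int_0^T\!\!\int_\Omega e+\int_0^T\!\!\int_\Gamma\mu\lesssim\mathcal E. \tag{6.1}$$

Fix a collar $\Omega_0=\{x\in\Omega:d(x)<d_0\}$ with smooth normal coordinates $x=\xi-z\,\mathbf n(\xi)$, where $z=d(x)$. For $x\in\Omega_0$ let
$$U_1(t,x)=\sup_\psi\Big|\int\psi\,\nabla u(t)\Big|,\qquad U_2(t,x)=\sup_\psi\Big|\int\psi\,\Delta u(t)\Big| .$$
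The suprema are over $\psi\in C_c^\infty(B_{z/4}(x))$ with $|\nabla^j\psi|\le z^{-3-j}$ for $j\le3$. Let $U_1^*(t,x)$ be the supremum of $U_1(s,x)$ over $\max(t-z^2,t_0/2)\le s\le t$.

**Proposition 11.** *We have*
$$\sup_{t_0<t<T}\int_{\Omega_0}U_1^*+\int_{t_0/2}^T\int_{\Omega_0}U_2^{4/3}+\int_{t_0/2}^T\int_\Gamma|\nabla u|^{3/2}\lesssim\mathcal E .$$

*Proof. Step 1: kernel bounds.* Let $H_\tau$ denote the Dirichlet heat semigroup and also its kernel. Then $0\le H_\tau(x,y)\le G_\tau(x-y)$. Rescaled interior and boundary estimates for the heat equation give the standard bounds
$$|\nabla_x^j\nabla_y^lH_\tau(x,y)|\lesssim\tau^{-(3+j+l)/2}e^{-c|x-y|^2/\tau},\qquad\tau\le1. \tag{6.2}$$
Let $\psi$ be as above. Put $\sigma=z+\sqrt\tau$ and $\mathcal G(y)=\sigma^{-6}e^{-c|y-\xi|^2/\sigma^2}$, with a smaller $c$. Then
$$|H_\tau\Delta\psi|\lesssim z\,\mathcal G,\qquad|H_\tau\nabla\psi|\lesssim\sigma^2\mathcal G,\qquad|H_\tau\nabla\psi-\mathbf 1_{\tau\le z^2}\nabla\psi|\lesssim\tau\,\mathcal G. \tag{6.3}$$

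For $\tau\le z^2$, these follow from $H\le G$ and $H_\tau\nabla\psi-\nabla\psi=\int_0^\tau H_s\Delta\nabla\psi\,ds$. For $\tau>z^2$, move the derivatives onto the kernel and use (6.2). In the first bound, the factor $z$ arises because $\Delta_xH_\tau=\partial_\tau H_\tau$ vanishes at $x=\xi$.

By the definition of $\mu$, we also have
$$\int\mathcal G\,|f(s)|\,dy\lesssim\sigma^{-3}\mu(s,\xi). \tag{6.4}$$

*Step 2: the bound on $U_1^*$.* Integrating by parts in the pressure term gives $|\int\partial_i\psi\,f|\lesssim\operatorname{avg}_{B_{z/4}(x)}e$. Use Duhamel's formula for $\vartheta u$, the third bound in (6.3), and (6.4). For $t'\ge t_0/2$ this gives
$$U_1(t',x)\lesssim\int_0^T\operatorname*{avg}_{B_{z/4}(x)}e(s)\,ds+\int_0^{t'}\frac{(t'-s)\,\mu(s,\xi)}{(z+\sqrt{t'-s})^3}\,ds .$$
If $t-z^2\le t'\le t$, then $z+\sqrt{t-s}\le2(z+\sqrt{t'-s})$. So $U_1^*(t,x)$ obeys the same bound with $t'=t$. Now integrate over $\Omega_0$. Since $\int_0^\infty\tau(z+\sqrt\tau)^{-3}dz=\frac12$, Fubini's theorem and (6.1) give $\int_{\Omega_0}U_1^*\lesssim\mathcal E$.

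*Step 3: localization at a boundary point.* Fix $\xi$ such that $\mu=\mu(\cdot,\xi)\in L^1(0,T)$. Let $R=R(t)$ be the scale given by Lemma 4 for $\theta=\frac12$ and $m=\mu$. Let $t>t_0/2$, so that $\vartheta=1$ on $[t-R^2,t]$.

By Cauchy–Schwarz, $\int_{B_R(\xi)}|u|\lesssim R^{7/2}\mu^{1/2}$. Hence
$$\int_{t-R^2}^t\int_{B_R(\xi)}|u|\lesssim R^4\Big(R\int_{t-R^2}^t\mu\Big)^{1/2}\le R^4. \tag{6.5}$$
With $\zeta(s,y)=\chi_R(t-s,y-\xi)$ we have
$$(\partial_s-\Delta)(\zeta u)=\zeta f+(\partial_s\zeta+\Delta\zeta)u-2\partial_j(u\,\partial_j\zeta).$$
Apply Duhamel's formula. The last two terms are supported at parabolic distance $\gtrsim R$ from $\{t\}\times B_{R/4}(\xi)$. By (6.2) and (6.5), they contribute $O(R^{-1-j})$ to $\nabla^ju(t)$ in that ball. The first term is estimated by (6.3) and (6.4). For $z\le R/8$ we obtain
$$U_1(t,x)\lesssim R^{-2}+\int_{t-R^2}^t\frac{\mu(s)\,ds}{(t-s)^{1/2}},\qquad U_2(t,x)\lesssim R^{-3}+\int_{t-R^2}^t\frac{z\,\mu(s)\,ds}{(z+\sqrt{t-s})^3}. \tag{6.6}$$

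*Step 4: the remaining two bounds.* For a.e. $t$ we have $\nabla u(t)\in W^{1,q}(\Omega)$. Its trace is the $L^1(\Gamma)$ limit of $(\nabla u*\eta_{z/4})(\xi-z\mathbf n)$ as $z\to0$. So the trace satisfies the first bound in (6.6). By Hölder's inequality and $\int_{t-R^2}^t\mu\le R^{-1}$,
$$|\nabla u(t,\xi)|^{3/2}\lesssim R^{-3}+R^{-1/2}\int_{t-R^2}^t\frac{\mu(s)\,ds}{(t-s)^{3/4}}\le R^{-3}+I_{1/4}\mu(t). \tag{6.7}$$
In the same way, for $z\le R/8$,
$$U_2^{4/3}\lesssim R^{-4}+R^{-1/3}\int_{t-R^2}^t\frac{z^{4/3}\mu(s)\,ds}{(z+\sqrt{t-s})^4}.$$
For $z>R/8$, we use $U_2\lesssim a/z$ and (2.3) to get $U_2^{4/3}\lesssim a^2+z^{-4}$. Since $\int_0^\infty z^{4/3}(z+\sqrt\tau)^{-4}dz=C\tau^{-5/6}$, it follows that
$$\int_0^{d_0}U_2^{4/3}\,dz\lesssim R^{-3}+I_{1/6}\mu(t)+\int_0^{d_0}a^2\,dz. \tag{6.8}$$

By Lemma 4(ii), (iii),
$$\int_{t_0/2}^T\big(R^{-3}+I_{1/4}\mu+I_{1/6}\mu\big)\,dt\lesssim t_0^{-1/2}+\int_0^T\mu(t,\xi)\,dt .$$
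Integrate (6.7) and (6.8) first in $t$ and then in $\xi$. We conclude by (6.1) and (2.1). $\square$

## 7. Proof of Theorem 1

The pressure bound is Proposition 9, and the bound on $\Gamma$ is in Proposition 11. Third derivatives were treated in Section 3. It remains to pass from the averages $U_2$ and $U_1$ to $\nabla^2u$ and $\nabla u$. We set $U_2$ and $U_1^*$ equal to zero outside $(t_0/2,T)\times\Omega_0$.

Along a trajectory in $\Omega$, let $r$ come from Lemma 4 with $\theta=1$ and $m=\Lambda a^2$. For $t>t_0$ put
$$x=X(t),\qquad z=d(x),\qquad\rho=\min(r(t),z/8).$$
By (2.5), $B_\rho(X(s))\subset B_{z/4}(x)$ for $s\in[t-\rho^2,t]$. So Lemma 5 applies with radius $\rho$.

For $\varepsilon\le\rho/4$ take $\Phi=\chi_\rho\cdot(G_\tau*\eta_\varepsilon)$. Then $\Phi(0)=\eta_\varepsilon$, and $\rho^2\Phi'(\tau)$ is a bounded multiple of a bump at scale $\rho$. With $\sigma=\varepsilon+\sqrt\tau$ we have $|\nabla^j\Phi|\lesssim\sigma^{3-j}(\sigma+|y|)^{-6}$. Hence, by (2.2),
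$$|\nabla^2\Phi*(\tilde u\otimes\tilde u)|\lesssim a^2,\qquad|\nabla^3\Phi*(\tilde u\otimes\tilde u)|\lesssim\tau^{-1/2}a^2. \tag{7.1}$$

Let $M_t$ be the maximal operator in time at fixed $x$. We claim that
$$\int_{t-\rho^2}^t|\Phi'*\Delta u|\,ds\lesssim r^{-3}+M_tU_2(t,x),\qquad\int_{t-\rho^2}^t|\Phi'*\nabla u|\,ds\lesssim r^{-2}+U_1^*(t,x). \tag{7.2}$$
There are two cases.

- If $\rho=z/8$ and $z<d_0$, then $\rho^2\Phi'(t-s,X(s)-\cdot)$ is a bounded multiple of a test function in the definition of $U_j(s,x)$. This gives (7.2).
- Otherwise $\rho\ge\min(r,d_0/8)\gtrsim r$, since $r\le 1$. Then (7.2) follows from (2.2) and $\operatorname{avg}_{(t-r^2,t)}a\le r^{-2}$.

**Second derivatives.** Use (2.7) with $\alpha=0$, together with (7.1), (7.2) and (3.4), and let $\varepsilon\to0$. For almost every trajectory and time,
$$|\Delta u(t,x)|^{4/3}\lesssim r(t)^{-4}+I_{1/3}m(t)+\big(M_tU_2(t,x)\big)^{4/3}.$$
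Integrate over $t\in(t_0,T)$ and $x_0\in\Omega$. By Lemma 4 and (2.4), the first two terms contribute $O(t_0^{-1}+\mathcal D)$. By preservation of measure, the maximal theorem in time and Proposition 11, the last term contributes $O(\mathcal E)$.

Since $u(t)\in H^1_0(\Omega)$, elliptic regularity gives $\|\nabla^2u(t)\|_{4/3}\lesssim\|\Delta u(t)\|_{4/3}$. This proves the bound on $\nabla^2u$.

**First derivatives.** Fix $t>t_0$ with $u(t)\in H_0^1$. Use (2.6) with $K=\partial_i\Phi\,\mathrm{Id}$, together with (7.1), (7.2) and the bound $r^{-2}\le10/t+\|m\|_1$. Extending $|\nabla^2p|$ by zero, we obtain
$$|\nabla u(t)*\eta_\varepsilon|(x)\lesssim\frac1{t_0}+\int_0^Ta^2\,ds+U_1^*(t,x)+\int_{t_0/2}^t\big(G_{t-s}*\eta_\varepsilon*|\nabla^2p(s)|\big)(X(s))\,ds .$$
For every $\varepsilon$, the integral of the last term over $x_0$ is at most $\int_{t_0/2}^T\int_\Omega|\nabla^2p|$. Take the lower limit along a sequence $\varepsilon\to0$ and integrate over $x_0\in\Omega$. Fatou's lemma, (2.4), and Propositions 9 and 11 give
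$$\int_\Omega|\nabla u(t)|\lesssim\mathcal E .$$
This completes the proof of Theorem 1. $\square$
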